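# Homotopic 2-cocycles with different K-theory, and a divisible unit in a reduced group C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a homotopy of 2-cocycles can change the isomorphism type of both K-groups of a reduced twisted C\*-algebra, already for a finitely presented group. For a suitable finitely generated group, the K-groups are pairwise non-isomorphic along an entire path of cocycles. The main step is a finitely presented group for which the class of the unit in $K_0(C_r^*)$ is divisible by every prime. This also gives finitely presented counterexamples to the injectivity of the Baum–Connes map and to the stable Gromov–Lawson–Rosenberg conjecture for the reduced index.

## 1. Introduction

### Previous results

Gillaspy [Gi1] asked when a homotopy $(\omega_t)$ of 2-cocycles on a groupoid $\mathcal G$ gives
$$K_*(C_r^*(\mathcal G,\omega_0))\cong K_*(C_r^*(\mathcal G,\omega_1)),\tag{1}$$
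and noted that she knew of no example where (1) fails. It holds in the following cases:

- groups satisfying the Baum–Connes conjecture with coefficients [ELPW], and their transformation groupoids [Gi1];
- higher-rank graphs and related structures [Gi2, MS];
- ample groupoids, under a Baum–Connes hypothesis [Bö].

The Baum–Connes conjecture with coefficients fails in general [HLS]. In 2026, preprints of OpenAI disproved it without coefficients, both for injectivity [O1] and for surjectivity [O2, O3]; see also [Yu].

In [O1], the Bott class of a subgroup $\mathbb Z^2$ dies in $K_0(C_r^*G)$, although it is detected by $H^2(G)$. It follows readily that the evaluation map of a homotopy of cocycles need not be injective on K-theory. This does not decide (1), since the K-groups themselves are unknown. Moreover, that group is not known to be finitely presented, so it does not give examples among closed manifolds.

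### New results

**Theorem A.**

1. There are a finitely presented group $G$ and a cocycle $c\in Z^2(G,\mathbb Z)$ such that, for $i=0,1$ and every irrational $t$,
$$K_i(C_r^*(G,e^{2\pi\mathrm itc}))\not\cong K_i(C_r^*G).$$
2. There are a finitely generated group $G$ and a homotopy $(\omega_t)_{t\in[0,1]}$ with $\omega_0=1$ such that, for each $i$, the groups $K_i(C_r^*(G,\omega_t))$ are pairwise non-isomorphic.

The next theorem is what lets us control whole K-groups. For every group, the trivial representation shows that $[1]$ is indivisible in topological K-theory and in the K-theory of the maximal C\*-algebra. The reduced C\*-algebra can lose this integrality completely.

**Theorem B.** There are finitely presented groups $U\le\widehat U$ with the following properties.

1. For every prime $p$, the group $U$ has a subgroup of order $p$ whose averaging projection $a$ satisfies $p[a]=[1]$, both in $K_0(C_r^*U)$ and in $KO_0(C_r^*(U;\mathbb R))$.
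2. For every C\*-algebra $A$, the groups $K_*(A\otimes C_r^*\widehat U)$ are $\mathbb Q$-vector spaces.
3. The algebra $C_r^*(\bigoplus_{\mathbb N}U)$ absorbs the universal UHF algebra tensorially.

The stable Gromov–Lawson–Rosenberg conjecture ([RS]; [LR, Conjecture 3.23]) concerns a closed connected spin manifold of dimension $n\ge5$ with fundamental group $\pi$. It asserts that the product of the manifold with some power of the Bott manifold admits positive scalar curvature if and only if its index in $KO_n(C_r^*(\pi;\mathbb R))$ vanishes. Schick disproved the unstable version [Sch]. Stolz proved the stable version when the real assembly map is injective [LR, Theorem 3.24].

**Theorem C.** Let $\pi$ be a countable group containing $U$.

1. The Baum–Connes map $K_0^{\rm top}(\pi)\to K_0(C_r^*\pi)$ is not rationally injective.
2. If $\pi$ is finitely presented, the stable Gromov–Lawson–Rosenberg conjecture fails for a closed spin $9$-manifold with fundamental group $\pi$.

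Our groups have torsion and are not exact. We make no claim about the maximal assembly map or the maximal index.

### Method

All three theorems follow from Theorem 2.1, which approximates an infinite band matrix by a single finite matrix over a group ring.

Its architecture is that of [O1]. A cover of a layered expander serves as a graphical relator, and the Cayley graph splits into a forest and disjoint parts of copies of that relator. An Eilenberg swindle then runs along the layers. The idea of attaching finite "lamp" groups constrained by linear codes appears in [O3, Yu], where the lamps generate an abelian normal subgroup.

The main new ingredient is a nonamenable system of lamps. Lamps in a common copy of the relator commute, while other lamps at a common vertex are free (Lemma 6.1). This lets the swindle move the projections of *trivial* characters. The construction is also computable, which yields finite presentations. No result of [O1, O2, O3, Yu] is used in the proofs.

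**Conventions.** Tensor products are minimal, and $\mathsf e_{i,j}$ denotes a matrix unit. We realize $C_r^*G$ through $(\rho(g)\xi)(x)=\xi(xg)$. A recursive presentation has a recursively enumerable set of relations.

## 2. The simulation theorem and the swindle

Fix a prime $p$. Let $M=\bigoplus_{n\ge1}\langle y_n\rangle$, where each $y_n$ has order $p$. Put $M_n=\langle y_1,\dots,y_n\rangle$, and let $a_n$ be its averaging projection. Set
$$H=GL_\infty(\mathbb F_p)\times\mathbb Z^2,\qquad L=M\rtimes H,$$
where $GL_\infty=\bigcup_n GL_n$ and $\mathbb Z^2$ acts trivially.

A *band pattern* is a finite set $\mathcal T$ together with the following data for each $\tau\in\mathcal T$:

- a complex $m\times m$ matrix $A_\tau$;
- offsets $\alpha_\tau,\beta_\tau\in\{0,1\}$;
- a computable sequence $l_{\tau,n}\in L$, such that $l_{\tau,n}$ commutes with $a_n$ if $A_\tau\ne0$.

For a group $G\ge L$ and an integer $n_0$, put $\mathcal H=\mathbb C^m\otimes\ell^2G$. The pattern defines a bounded operator
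$$W=\sum_{\tau}\sum_{n\ge n_0}\mathsf e_{n+\alpha_\tau,\,n+\beta_\tau}\otimes A_\tau\otimes\rho(a_nl_{\tau,n})\quad\text{on }\bigoplus_{n\ge n_0}\mathcal H=\mathcal H\oplus\bigoplus_{n>n_0}\mathcal H.$$

**Theorem 2.1.** For every band pattern and $\varepsilon>0$ there are an integer $n_0$, a group $G\ge L$, a matrix $T\in \mathrm{Mat}_{2m}(\mathbb CG)$ and an isometry $J:\bigoplus_{n>n_0}\mathcal H\to\mathcal H$ with
$$\|\rho(T)-(1\oplus J)W(1\oplus J)^*\|<\varepsilon.$$
If the $A_\tau$ are real, so is $T$.

Moreover, $G=\widetilde G/\langle z\rangle$, where $\widetilde G$ is finitely generated and recursively presented and $z$ is central of infinite order. Lifts of the standard generators of $\mathbb Z^2\le L$ have commutator $z$.

The proof occupies Sections 4–7. The isometry $J$ is not required to be equivariant.

We define endomorphisms $\sigma_0,\sigma_1$ of $L$. Both send $y_n$ to $y_{n+1}$ and $h\in GL_\infty$ to $1\oplus h$. On $\mathbb Z^2$, the map $\sigma_0$ is the identity and $\sigma_1$ is $\operatorname{diag}(p,1)$. Their images centralize $y_1$, so $\Phi_i(g)=a_1\sigma_i(g)$ defines a \*-endomorphism of $C^*L$. It satisfies $\Phi_i^n(g)=a_n\sigma_i^n(g)$.

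**Proposition 2.2.** Suppose that $x_i\in K_0(C^*L)$ is fixed by $\Phi_i$, for $i=0,1$. Then $x_0+x_1$ vanishes in $K_0(C_r^*G)$ for some $G$ as in Theorem 2.1. The same holds in real K-theory.

*Proof.* First consider one class $x=[P]-[Q]$ fixed by $\Phi=\Phi_i$. After adding the same identity matrix to $P$ and $Q$ and enlarging the matrix size $m$, we may assume that $PQ=0$ and that there is $u\in \mathrm{Mat}_2(\mathrm{Mat}_m(C^*L))$ with
$$u^*u=\operatorname{diag}(P,\Phi Q),\qquad uu^*=\operatorname{diag}(Q,\Phi P).$$

For $w\in \mathrm{Mat}_2(\mathrm{Mat}_m(C^*L))$, let $w_{[n]}$ be $\rho(\Phi^nw)$ acting on coordinates $n,n+1$. Put $W(w)=\sum_{n\ge n_0}w_{[n]}$, so that $\|W(w)\|\le2\|w\|$. For $w=u-\operatorname{diag}(0,\Phi(P+Q))$ we have
$$(0\oplus1)+W(w)=\sum_{n\ge n_0}u_{[n]}+\sum_{n>n_0}\mathsf e_{n,n}\otimes\rho\bigl(1-\Phi^n(P+Q)\bigr).$$
The summands have orthogonal initial projections and orthogonal final projections. So, for any $G$ and $n_0$, this is a partial isometry from $\Phi^{n_0}P\oplus1$ to $\Phi^{n_0}Q\oplus1$.

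Choose $w'$ over $\mathbb CL$ with $\|w-w'\|<1/4$. Then $W(w')$ comes from a band pattern. Apply Theorem 2.1 to this pattern with $\varepsilon=1/2$. The operator
$$Z=(0\oplus1)+(1\oplus J)W(w)(1\oplus J)^*$$
on $\mathcal H\oplus\mathcal H$ is a partial isometry from $P'=\Phi^{n_0}P\oplus1$ to $Q'=\Phi^{n_0}Q\oplus1$. Its distance from $(0\oplus1)+\rho(T)$ is less than $1$.

Hence $Q'((0\oplus1)+T)P'$ maps the range of $P'$ invertibly onto the range of $Q'$. Its polar part lies in $\mathrm{Mat}_{2m}(C_r^*G)$, and so $x=\Phi_*^{n_0}x$ vanishes in $K_0(C_r^*G)$.

For two classes, apply Theorem 2.1 once to the block-diagonal sum of the two patterns. The real case is identical. ∎

Exactly $p$ subgroups of order $p$ in $M_2$ differ from $M_1$, and each is conjugate to $M_1$ in $L$. Sorting the characters of $M_2$ by their kernels writes $1-a_1$ as an orthogonal sum of $p$ conjugates of $a_1-a_2$. Thus, over $\mathbb R$ or $\mathbb C$,
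$$[1]-[a_1]=p([a_1]-[a_2]).\tag{2}$$
Let $\beta\in K_0(C^*\mathbb Z^2)$ be the rank-zero Bott generator. The map $\operatorname{diag}(p,1)$ multiplies it by $p$.

**Corollary 2.3.**

(a) For each $p$, some $G$ as in Theorem 2.1 satisfies $p[a_1]=[1]$ in $KO_0(C_r^*(G;\mathbb R))$, and hence in $K_0(C_r^*G)$.

(b) For $p=2$, some $G$ as in Theorem 2.1 satisfies $\beta=0$ in $K_0(C_r^*G)$.

*Proof.* For (a), the class $p[a_1]-[1]$ is fixed by $\Phi_0$, by (2). For (b), take
$$x_0=(2[a_1]-[1])\otimes\beta,\qquad x_1=2([1]-[a_1])\otimes\beta.$$
By (2), $\Phi_i$ fixes $x_i$. Their sum is $\beta$. ∎

## 3. Proofs of Theorems A, B and C

We use two theorems of Higman [Hig]. Every finitely generated recursively presented group embeds in a finitely presented group. There is a finitely presented group $U$ containing every finitely presented group.

### Proof of Theorem B

Take this group $U$. It contains the groups of Corollary 2.3(a), which gives part 1.

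For part 2, fix an embedding $U\times U\le U$, and let $\varphi:U\to U$ be its restriction to the first factor. The ascending HNN extension $\widehat U=U*_\varphi$ is finitely presented. It equals $U_\infty\rtimes\mathbb Z$, where $U_\infty=\varinjlim(U,\varphi)$.

The map induced by $\varphi$ on $K_*(A\otimes C_r^*U)$ factors through
$$x\longmapsto x\otimes[1]=p\,(x\otimes[a]).$$
It therefore kills elements of order $p$ and takes values in multiples of $p$, for every prime $p$. So $K_*(A\otimes C_r^*U_\infty)$ is a $\mathbb Q$-vector space. The Pimsner–Voiculescu sequence and the five lemma give the same conclusion for $\widehat U$.

For part 3, $C_r^*(U*\mathbb Z)$ has stable rank one [DHR], and hence cancellation of projections. By part 1 it contains $\mathrm{Mat}_p(\mathbb C)$ unitally for every $p$. Since $U*\mathbb Z$ embeds in $U$, each $\mathrm{Mat}_p(\mathbb C)$ is a tensor factor of $C_r^*U$. Use each prime infinitely often in the infinite tensor power of $C_r^*U$. ∎

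### Proof of Theorem C

Take $p=2$. The class $2[a]-[1]$ comes from the representation ring of a subgroup of order two, so it defines an element $x\in K_0^{\rm top}(\pi)$. The reduced assembly map kills $x$. The maximal assembly map followed by the trivial representation sends $x$ to $1$. Hence $x$ has infinite order, which proves part 1.

For part 2, embed a finite 2-complex with fundamental group $\pi$ in $\mathbb R^{10}$, and let $Y$ be the boundary of a smooth regular neighbourhood. Then $Y$ is a spin manifold with fundamental group $\pi$, and it is spin null-bordant over $B\pi$.

Let $\Sigma^9$ be a homotopy sphere with nonzero invariant $\alpha(\Sigma)\in KO_9(\mathbb R)=\mathbb Z/2$; see [Hit]. By bordism invariance, the index of $Y\#\Sigma$ in $KO_9(C_r^*(\pi;\mathbb R))$ is
$$\alpha(\Sigma)\cdot[1]=2\alpha(\Sigma)\cdot[a]=0.$$
The ordinary $\alpha$-invariant of $Y\#\Sigma$ is nonzero, and it stays nonzero after taking products with Bott manifolds. By Hitchin's theorem [Hit], none of these products admits positive scalar curvature. ∎

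### Proof of Theorem A

**Lemma 3.1.** There are a finitely presented group $B\ge\mathbb Z^2$ and a class in $H^2(B;\mathbb Z)$ restricting to a generator of $H^2(\mathbb Z^2;\mathbb Z)$, such that $\beta=0$ in $K_0(C_r^*B)$.

*Proof.* Take $\widetilde G$ and $z$ from Corollary 2.3(b). It suffices to embed $\widetilde G$ in a finitely presented group $\widetilde B$ in which $z$ stays central, and then to put $B=\widetilde B/\langle z\rangle$. We use Higman's rope trick; see [OH] for a stronger statement.

Write $\widetilde G=F/\mathcal N$, with $F$ free of finite rank. The double $F_1*_{\mathcal N}F_2$ is recursively presented, so it embeds in a finitely presented group $P$. Let $\phi$ be the homomorphism from the double to $\widetilde G$ that is the quotient map on $F_1$ and trivial on $F_2$. Let $\widetilde B$ be the HNN extension of $P\times\widetilde G$ given by
$$t(x,z^k)t^{-1}=(x,\phi(x)z^k)\qquad(x\in F_1*_{\mathcal N}F_2,\ k\in\mathbb Z).$$

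Finitely many relations suffice for $\widetilde B$: those of $P$, the commutation of $P$ with $F$, the centrality of $z$, and the displayed relations for generators $x$ with $k=0$. Indeed, for $w\in\mathcal N$ these give $w_1w=tw_1t^{-1}=tw_2t^{-1}=w_2=w_1$, so $w=1$. ∎

Now let $E\le\Delta$ be countable groups and let $\omega$ be a cocycle on $\Delta$. Put
$$G=(\Delta\times\widehat U)*_E(\Delta\times\widehat U),$$
and pull $\omega$ back along the natural map $G\to\Delta$. Inclusion induces
$$j_i:K_i(C_r^*(E,\omega))\longrightarrow\mathcal V_i:=K_i(C_r^*(\Delta,\omega)\otimes C_r^*\widehat U).$$
The groups $\mathcal V_i$ are $\mathbb Q$-vector spaces by Theorem B. Every element of $\ker j_0$ has canonical trace zero.

Pimsner's six-term sequence for groups acting on trees [Pi] holds for reduced crossed products with arbitrary coefficients. By the stabilization trick [PR], it applies to twisted group algebras. It gives exact sequences
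$$0\to\mathcal V_i\oplus\operatorname{coker}j_i\to K_i(C_r^*(G,\omega))\to\ker j_{1-i}\to0.$$
The left term is divisible, so
$$K_i(C_r^*(G,\omega))\cong\mathcal V_i\oplus\operatorname{coker}j_i\oplus\ker j_{1-i}.\tag{3}$$

**Part 1.** Take $E=\mathbb Z^2$, $\Delta=B$ and $\omega=e^{2\pi\mathrm itc}$, where the normalized cocycle $c$ represents the class in Lemma 3.1. Then $G$ is finitely presented.

The algebra $C^*(E,\omega)$ is a rotation algebra. Both its K-groups are $\mathbb Z^2$, and the trace is injective on $K_0$ when $t$ is irrational. Thus $\ker j_0=0$ for irrational $t$, while $\ker j_0=\mathbb Z\beta$ for $t=0$. By (3):

- $K_1$ is divisible for irrational $t$, but has a direct summand $\mathbb Z$ for $t=0$;
- the torsion subgroup of $K_0$ is $(\mathbb Q/\mathbb Z)^2$ for irrational $t$, but is $\mathbb Q/\mathbb Z$ for $t=0$.

**Part 2.** Choose distinct primes $p_1,q_1,p_2,q_2,\dots$, and put
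$$E_k=\mathbb Z[1/p_k]\times\mathbb Z[1/q_k],\qquad E=\mathop{*}_kE_k,\qquad\Delta_0=\mathop{*}_k\,(E_k*_{\mathbb Z^2}B).$$
The Higman–Neumann–Neumann construction [LS, IV.3.1] embeds $\Delta_0$ in a finitely generated group $\Delta$. This group is an HNN extension of $\Delta_0*\mathbb Z*\mathbb Z$ over a free subgroup. The resulting $G$ is finitely generated.

With suitable orientations, the area class of $E_k$ and the class of Lemma 3.1 agree on $\mathbb Z^2$. By Mayer–Vietoris they combine into a class in $H^2(\Delta_0;\bigoplus_k\mathbb R)$, with the $k$th free factor contributing to the $k$th summand. This class extends to $\Delta$, because the HNN edge group is free. Represent the extension by a normalized cocycle $(c_k)_k$. For $\theta\in\mathbb R^{\mathbb N}$ put
$$\omega_\theta=\exp\Bigl(2\pi\mathrm i\sum_k\theta_kc_k\Bigr).$$
The sum is finite at each pair of group elements.

By Elliott's computation for torsion-free abelian groups [El], and by Pimsner's sequence,
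$$K_0(C_r^*(E,\omega_\theta))=\mathbb Z[1]\oplus\bigoplus_k\mathbb Z[1/p_kq_k]\,\beta_k,\qquad K_1(C_r^*(E,\omega_\theta))=\bigoplus_kE_k,$$
where $\beta_k$ has trace $\theta_k$. If $\theta_k\ne0$, the trace shows that $j_0$ is injective on $\mathbb Z[1/p_kq_k]\beta_k$. If $\theta_k=0$, then $\omega_\theta$ is a coboundary on $E_k*_{\mathbb Z^2}B$ and $\beta_k$ is the Bott class. In that case $j_0(\beta_k)=0$. Since $\mathcal V_0$ is torsion-free, $j_0$ then kills the whole summand.

Now pull $\omega_\theta$ back to $G\times\mathbb Z$. Each of its twisted K-groups is the direct sum of the two groups in (3). The quotient by the maximal divisible subgroup is therefore $\ker j_0\oplus\ker j_1$. This quotient has a nonzero element divisible by all powers of $p_kq_k$ exactly when $\theta_k=0$. So the isomorphism type of either K-group determines the set $\{k:\theta_k=0\}$.

Enumerate the rationals in $[0,1]$ as $(r_k)$, and set $\theta_k(t)=\max(0,t-r_k)$. This defines a homotopy on $G\times\mathbb Z$ starting at the trivial cocycle. The set $\{k:\theta_k(t)=0\}$ determines $t$. ∎

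## 4. A labelled graph with lamps

We now prove Theorem 2.1. Add to $\mathcal T$ a term with $A_\tau=0$ and $\alpha_\tau=\beta_\tau=0$, whose sequence $l_{\tau,n}$ lies in $H$ and takes every value in $H$ infinitely often. This does not change $W$.

Let $d-1\equiv1\pmod4$ be a large prime, and put $D=2d|\mathcal T|+2$. We choose $d$ first, and then take $n_0$ sufficiently large in terms of $d$. Constants in $O(\cdot)$ depend only on the pattern, and $o(1)$ refers to $n_0\to\infty$.

Call $(\tau,n)$ *admissible* if $n+\alpha_\tau>n_0$ and $n+\beta_\tau>n_0$. An oriented edge $f$ runs from $f^-$ to $f^+$. A *circuit* is a simple closed path.

### The graph

Let $q_n$ be the $n$th prime $q\equiv1\pmod4$ modulo which $d-1$ is a quadratic non-residue. Put $b_n=q_n(q_n^2-1)/2$. By the prime number theorem in arithmetic progressions, $b_{n+1}/b_n\to1$, and $n^2\le b_n\le n^4$ for large $n$.

For large $n$, [LPS] gives a connected $d$-regular bipartite graph $Y_n$ with sides of size $b_n$ and girth at least $\log_Dn$. All singular values of its biadjacency matrix other than $d$ are at most $2\sqrt d$.

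The graph $\Theta$ has vertex set $\bigsqcup_{n>n_0}V_n$, where the *layer* $V_n$ has $b_n$ elements. Begin with an oriented ray passing through all the vertices, layer by layer, from an initial vertex $v_*$. Then treat the admissible pairs $(\tau,n)$ in order of increasing $n$, as follows.

1. Add a disjoint copy of $Y_n$, oriented from its first side to its second.
2. One at a time, identify $b_n-n$ vertices of the first side with distinct vertices of $V_{n+\alpha_\tau}$. Do the same for the second side and $V_{n+\beta_\tau}$. Always identify vertices at distance at least $\lfloor\log_Dn\rfloor$ in the current graph.
3. Delete the other $2n$ vertices of the copy. Call the set of surviving edges $\mathcal E_{\tau,n}$.

Degrees never exceed $D$, so at most $n$ vertices are too close to a given one. Hence step 2 is always possible. The construction is computable.

For $v\in V_n$, put $\ell(v)=\lfloor\frac1{30}\log_Dn\rfloor$. Let $\operatorname{Ball}(v)$ be the subgraph spanned by the vertices within distance $10\ell(v)$ of $v$. Let $\xi_n\in\ell^2(V_n)$ be the normalized constant vector.

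**Lemma 4.1.**

(a) For admissible $(\tau,n)$,
$$\Bigl\|d^{-1}\sum_{f\in\mathcal E_{\tau,n}}\mathsf e_{f^-,f^+}-\xi_{n+\alpha_\tau}\xi_{n+\beta_\tau}^*\Bigr\|\le3/\sqrt d.$$

(b) If $\mathcal E\subset\mathcal E_{\tau,n}$ has at most $b_n/d$ elements, then $\|d^{-1}\sum_{f\in\mathcal E}\mathsf e_{f^-,f^+}\|\le3/\sqrt d$.

(c) For $v\in V_n$, $\operatorname{Ball}(v)$ is a tree with at most $\sqrt n$ vertices.

*Proof.* For (a), compress the biadjacency matrix of $Y_n$ to the retained vertices. These form a proportion $1-o(1)$ of each side and of each of the two layers.

For (b), the matrix is dominated entrywise by a compression to two sets of at most $b_n/d$ vertices. Its norm is therefore at most $1/d+2/\sqrt d$.

For (c), a circuit containing an edge added at stage $n'$ was created at stage $n'$ or later. So it has length at least $\lfloor\log_Dn'\rfloor$. If the ball were not a tree, it would contain a circuit of length at most $20\ell(v)+1$. That circuit would use an edge from a stage $n'\ge n/2$, which is impossible. The ball has at most $D^{10\ell(v)+1}\le\sqrt n$ vertices. ∎

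### Labels

Given a labelling of the oriented edges of $\Theta$, a *piece* is a reduced path whose label can be read in $\Theta$ starting from two different vertices. We use this term for paths in any graph labelled by the same alphabet. Paths of length zero are pieces.

The next lemma is a variant of Osajda's labelling theorem [Os]. Its counting step uses Rosenfeld's method [Ro], which was applied to small cancellation in [EG].

**Lemma 4.2.** There is a computable labelling $f\mapsto s(f)$ onto a set $S$ with $|S|\le n_0^5$, and a partition of $S$ into at most $2D$ colours, with the following properties.

(a) Distinct edges with a common vertex have labels of different colours.

(b) The ray edges leaving vertices of $V_{n_0+1}$ have distinct labels.

(c) The label of an edge determines its term $\tau$, or that it is a ray edge.

(d) Every piece meeting $\operatorname{Ball}(v)$ has length at most $\ell(v)$.

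*Proof.* Let $\Theta_k$ be the subgraph spanned by the layers $V_n$ with $2^k\le n<2^{k+2}$. Only large $k$ give nonempty graphs. Fix a rational $0<\eta\le\frac1{60}\log_D2$, and put $m_k=\lceil\eta k\rceil$. Reduced paths of length $m_k$ in $\Theta_k$ are simple.

Since $\Theta_k$ has at most $2^{5(k+2)}$ vertices, there is a constant $C_1$, independent of $n_0$, with the following property. For each $m$, the graphs $\Theta_k$ with $m_k=m$ together contain at most $C_1^m$ simple paths of length $m$.

For a large constant $C_2$, we construct two markings $c_k',c_k''$ of the vertices of $\Theta_k$ by $C_2$ symbols.

*First marking.* We require that simple paths $(v_i)$ and $(v_i')$ of length $m=m_k$, with $v_i\ne v_i'$ for all $i$, read different words. The graph with edges $\{v_i,v_i'\}$ has more than $m$ vertices, none of them isolated. So under a random marking the two words agree with probability at most $C_2^{-m/2}$. A union bound gives $c_k'$ when $C_2>C_1^4$.

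*Second marking.* We proceed by induction on $k$. Call a word forbidden if $c_j''$ assigns it to a simple path of length $m_j$ in $\Theta_j$, for some $j<k$. We require that no simple path in $\Theta_k$ reads a forbidden word.

Let $\nu(Y)$ count the markings of a vertex set $Y$ that have no forbidden path inside $Y$. We show by induction on $|Y|$ that $\nu(Y\cup\{v\})\ge\frac12C_2\,\nu(Y)$ for $v\notin Y$. An invalid extension to $v$ is determined by a path through $v$ of some length $m$, a forbidden word, and a valid marking of $Y$ with $m$ vertices removed. So the number of invalid extensions is at most
$$\nu(Y)\sum_{m\ge1}(m+1)D^mC_1^m(2/C_2)^m\le\tfrac12C_2\,\nu(Y)$$
when $C_2$ is large. This proves the claim, so $c_k''$ exists.

Both markings can be found by exhaustive search. Put $c_k=(c_k',c_k'')$. For $v\in V_n$, let $k=k(v)=\lfloor\log_2n\rfloor$, and give $v$ the mark $(k\bmod3,\ c_{k-1}(v),\ c_k(v))$. The label of an edge records:

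- the marks of its two endpoints;
- its term, or that it is a ray edge;
- its colour in a greedy proper edge colouring with $2D$ colours;
- its initial vertex, if it is a ray edge leaving $V_{n_0+1}$.

This gives (a)–(c) and the bound on $|S|$.

Suppose that a reduced path $(v_i)$ of length $m_j$ in $\Theta_j$ has the same label as a path $(v_i')$ with $v_0'\ne v_0$. By (a), the second path is reduced and $v_i'\ne v_i$ for all $i$. The residues modulo 3 show that $k(v_i')-k(v_i)$ is constant, say equal to $j'-j$. So $(v_i')$ lies in $\Theta_{j'}$, and $c_{j'}(v_i')=c_j(v_i)$ for all $i$.

If $j'=j$, this contradicts the choice of the first marking. Otherwise, the initial segments of length $m_{\min(j,j')}$ contradict the choice of the second. So $\Theta_j$ contains no piece of length $m_j$.

Finally, any path of length $\ell(v)$ meeting $\operatorname{Ball}(v)$ lies in some $\Theta_j$ with $m_j\le\ell(v)$. Subpaths of pieces are pieces by (a), so (d) follows. ∎

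Write $A_s=A_\tau$ if the label $s$ belongs to the term $\tau$, and $A_s=0$ for ray labels.

### The cover and the lamps

For $f\in\mathcal E_{\tau,n}$, write $l_{\tau,n}=\mu_fh_f$ with $\mu_f\in M$ and $h_f\in H$, and put $n(f)=n$. For a ray edge leaving $V_n$, put $\mu_f=h_f=1$ and $n(f)=n-1$.

The covering graph $\widetilde\Theta$ has vertices $(h,v)$ for $h\in H$, and edges $(h,f)$ from $(h,f^-)$ to $(hh_f,f^+)$. It is connected, because of the ray and the added term. Labels, layers and the function $\ell$ lift to $\widetilde\Theta$. Each $\operatorname{Ball}(h,v)$ maps isomorphically onto $\operatorname{Ball}(v)$.

Put $r=\lfloor n_0^{1/3}\rfloor$. The *lamp group* is $\Lambda=\Lambda_0\times\langle\lambda_*\rangle$, where $\Lambda_0=(\mathbb Z/p)^r$ and $\lambda_*$ has order $p$.

**Lemma 4.3.** There is a computable family of homomorphisms $\iota_f:\Lambda\to M$, with $\iota_f(\Lambda_0)\subset M_{n(f)}$ and $\iota_f(\lambda_*)\in M_{n(f)}\mu_f$, satisfying the following.

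(a) Each nontrivial character of $M_n$ is trivial on $\iota_f(\Lambda_0)$ for at most $b_n/d$ edges $f\in\mathcal E_{\tau,n}$.

(b) For each vertex $\tilde v$ of $\widetilde\Theta$, the maps $h\iota_f(\cdot)h^{-1}$, indexed by the edges $(h,f)$ of $\operatorname{Ball}(\tilde v)$, together embed the direct sum of the corresponding copies of $\Lambda$ in $M$.

*Proof.* Choose the images of all basis vectors independently and uniformly in the prescribed sets. Since $|\mathcal E_{\tau,n}|\le db_n$ and $r\ge2d^2$, condition (a) fails for a given $(\tau,n)$ with probability at most
$$p^n\,2^{db_n}\,p^{-rb_n/d}\le p^n2^{-n^2}.$$

For (b), it suffices to consider $\tilde v=(1,v)$ with $v\in V_n$. There are at most $(r+1)\sqrt n$ independent random vectors to consider. Each is uniform on a coset of a subspace of dimension at least $n/2$. They are linearly dependent with probability at most $p^{(r+1)\sqrt n-n/2}$.

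The sum of all the failure probabilities is less than one, with a computable bound on its tails. Each bad event depends on finitely many $\iota_f$. Fix the $\iota_f$ one at a time, keeping the sum of the conditional failure probabilities below one. These sums are computable real numbers, so a suitable choice can be found by search at each step. The resulting family avoids every bad event. ∎

Since $|\mathcal E_{\tau,n}|>b_n/d$, part (a) implies that the images of the $\iota_f$ generate $M$.

## 5. The geometry of sheets

Let
$$\Gamma=\langle S\mid\text{labels of closed paths in }\widetilde\Theta\rangle,$$
and let $X$ be its Cayley graph, with edges $x\to xs$.

A circuit of $\widetilde\Theta$ through $v$ has length greater than $20\ell(v)\ge20$. By Lemma 4.2(d), every piece in a circuit $C$ has length less than $|C|/20$. Two lifts of the same path of $\Theta$ differ by a deck transformation. So $\widetilde\Theta$ satisfies the graphical small cancellation condition $Gr'(1/20)$ of [GS]. We use two standard consequences.

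**Convexity** [GS, Lemma 2.15]. Every label-preserving map $\widetilde\Theta\to X$ is an isometric embedding with convex image. We call these images *sheets*.

**Greendlinger's lemma.** Every reduced path of positive length in $X$ whose endpoints coincide contains an arc of a circuit $C$ of some sheet, of length greater than $0.85|C|$. This is the classical argument of [LS, V.4], applied to the diagrams of [Gr, Lemma 2.13], whose interior arcs are pieces.

Normalize the embedding so that $(1,v_*)\mapsto1$. The vertices $(h,v_*)$ then identify $H$ with a subgroup of $\Gamma$. The embedding has the form $(h,v)\mapsto hg_v$, where
$$g_{f^-}\,s(f)=h_f\,g_{f^+}.\tag{4}$$
We index the sheets by the cosets $\gamma H$. Every edge of $X$ lies in a sheet. A vertex common to two different sheets corresponds to two different vertices of $\Theta$. Therefore *a reduced path lying in two different sheets is a piece*.

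Call two vertices of a sheet $R$ *near in $R$* if they are joined within $R$ by a concatenation of at most three pieces.

Choose a base vertex $o\in X$ and a spanning tree of geodesics $[o,v]$, and put $|v|=\operatorname{dist}(o,v)$. For $v\in R$, consider the maximal terminal segment of $[o,v]$ that lies in $R$. Its first vertex is called an *entry point* of $R$. We say that $R$ *owns* $v$ if this segment is not a piece.

For each sheet $R$, choose an entry point $o_R$. Let $\ell_R$ be the value of $\ell$ at $o_R$ as a vertex of $R$, and put $t_R=|o_R|+5\ell_R$. A vertex $v\in R$ is *high in $R$* if $|v|>t_R$, and *low in $R$* otherwise.

**Lemma 5.1.**

(a) A vertex is owned by at most one sheet.

(b) Every edge outside the spanning tree lies in a sheet that owns both its endpoints.

(c) Any two vertices of $R$ that are not owned by $R$ are near in $R$.

(d) A high vertex of $R$ is owned by $R$, and is not near in $R$ to any vertex that $R$ does not own. Every low vertex is within distance $7\ell_R$ of $o_R$.

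*Proof.* (a) If two sheets contain $v$, the shorter of the two terminal segments lies in both. So it is a piece.

(b) Let the edge $e$ join $v$ to $w$. Apply Greendlinger's lemma to the reduced path $[o,v]\,e\,[w,o]$. A geodesic arc of $C$ has length at most $|C|/2$. So the arc provided by the lemma contains $e$, together with terminal segments of both $[o,v]$ and $[o,w]$. Each segment has length greater than $0.35|C|-1>|C|/20$, so neither is a piece.

(c) It suffices to join any two distinct entry points $v,w$ by a piece in $R$. If $o\in R$, convexity shows that $o$ is the only entry point. So assume $o\notin R$. Then the last edges of $[o,v]$ and $[o,w]$ lie outside $R$.

Let $\delta$ be a geodesic in $R$ from $v$ to $w$, and apply Greendlinger's lemma to the reduced path $[o,v]\,\delta\,[w,o]$. The resulting arc is not geodesic, so it crosses one of the corners $v,w$. It therefore contains an edge outside $R$. Hence its sheet differs from $R$, and its part along $\delta$ is a piece.

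If the arc crossed only one corner, its length would be less than $(0.5+0.05)|C|$. So it crosses both, and $\delta$ is a piece.

(d) By the proof of (c) and Lemma 4.2(d), all entry points are within $\ell_R$ of $o_R$. So vertices not owned by $R$ are within $2\ell_R$ of $o_R$. Vertices near to these are within $5\ell_R$ of $o_R$, and hence are low.

Finally, let $v\in R$ have entry point $v'$. Then
$$|v|=|v'|+\operatorname{dist}(v',v)\ge|o_R|+\operatorname{dist}(o_R,v)-2\ell_R.$$
This gives the bound for low vertices. ∎

## 6. The group

Take a copy $\Lambda_s$ of $\Lambda$ for each $s\in S$. Let $G$ be the quotient of $(\Gamma*_HL)*(\mathop{*}_s\Lambda_s)$ by the relations
$$g_{f^-}\,\lambda_{s(f)}\,g_{f^-}^{-1}=\iota_f(\lambda)\qquad(\lambda\in\Lambda,\ f\text{ an edge of }\Theta).\tag{5}$$
It is generated by $S$ and the $\Lambda_s$, because the images of the $\iota_f$ generate $M$. Killing $M$ and the $\Lambda_s$ gives a retraction $g\mapsto\bar g$ onto $\Gamma$. So $G=N\rtimes\Gamma$.

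Before the relations (5) are imposed, the kernel of this retraction is the free product of the following groups:

- $M_R=\gamma M\gamma^{-1}$, for each sheet $R=\gamma H$;
- $\Lambda_e=x\Lambda_sx^{-1}$, for each edge $e=(x\to xs)$ of $X$.

Thus $N$ is obtained from this free product by identifying, for each edge $e$ of each sheet $R$, the elements of $\Lambda_e$ with their images in $M_R$ under the translated lamp map.

**Lemma 6.1.** Every $\Lambda_e$ embeds in $G$. If the edges $e,e'$ share a vertex but lie in no common sheet, then $\Lambda_e$ and $\Lambda_{e'}$ generate their free product in $G$.

*Proof.* Take the base vertex $o$ to be an endpoint of $e$; for the second assertion, take the common endpoint. Call an edge $f$ of $R$ high or low in $R$ according as $f^-$ is high or low. By Lemma 5.1, an edge is high in at most one sheet. Edges at $o$ are never high, since $t_R\ge5$.

We define compatible homomorphisms $\phi_f:\Lambda_f\to\Lambda$ and $\phi_R:M_R\to\Lambda$ by induction on $k=0,1,\dots$. At step $k$ we do the following.

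1. Consider the edges $f$ with $|f^-|=k$. If $f=e$, let $\phi_f$ be the identity. If $f$ is high in a sheet $R$, let $\phi_f$ be induced by $\phi_R$, which is already defined. Otherwise let $\phi_f$ be trivial.
2. Consider the sheets $R$ with $t_R=k$. The low edges of $R$ lie in $\operatorname{Ball}(o_R)$, so their lamps are independent in the vector space $M_R$, by Lemma 4.3(b). Choose $\phi_R$ extending their maps $\phi_f$. If these maps are all trivial, take $\phi_R$ trivial.

This defines a homomorphism $\phi:N\to\Lambda$ and proves the first assertion. Construct $\phi'$ in the same way from $e'$.

We claim that no sheet $R$ has both $\phi_R$ and $\phi_R'$ nontrivial.

Suppose $\phi_R$ is nontrivial. Then $R$ has a low edge $f$ with $\phi_f$ nontrivial. Either $f=e$, or $f$ is high in a sheet $R^*$ with $\phi_{R^*}$ nontrivial and $t_{R^*}<t_R$. Iterating, we find distinct sheets $R_1,\dots,R_k=R$ with $e\subset R_1$, and vertices $v_0=o,v_1,\dots,v_{k-1}$, such that $v_i\in R_i\cap R_{i+1}$ is high in $R_i$ for $1\le i<k$.

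The sheet $R_i$ does not own $v_{i-1}$: this vertex is either $o$ or owned by $R_{i-1}$. By Lemma 5.1(d), $v_{i-1}$ and $v_i$ are not near in $R_i$ for $1\le i<k$.

Suppose $\phi_R'$ is also nontrivial, with corresponding sheets $R_1',\dots,R_{k'}'=R$. By hypothesis $R_1\ne R_1'$, so by symmetry we may assume $k\ge2$. Rename the sequence
$$R_{k'-1}',\dots,R_1',R_1,\dots,R_{k-1}$$
as $Q_1,\dots,Q_j$. Consecutive sheets in it are distinct, and $Q_j\ne R$. We have vertices $u_0,\dots,u_j$, with $u_0,u_j\in R$, such that $u_{i-1},u_i\in Q_i$ are not near in $Q_i$.

Nearness does not depend on the base vertex. So we may apply Lemma 5.1 with the new base vertex $u_0$. The sheet $Q_1$ does not own $u_0$, so by (c) it owns $u_1$. By (a), $Q_2$ does not own $u_1$, so it owns $u_2$. Continuing, $Q_j$ owns $u_j$.

However, the geodesic $[u_0,u_j]$ lies in $R$ by convexity. Its terminal segment in $Q_j\ne R$ is therefore a piece. This contradiction proves the claim.

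Let $\phi$ and $\phi'$ take values in the first and second factors of $\Lambda*\Lambda$. By the claim, their pointwise product is a homomorphism on each $M_R$, and hence on each $\Lambda_f$. These homomorphisms are compatible, so they define a homomorphism $N\to\Lambda*\Lambda$. It maps $\Lambda_e$ and $\Lambda_{e'}$ identically onto the two factors. ∎

The kernel of $L\to G$ lies in $M$, is $H$-invariant, and is a proper subgroup of $M$ by Lemma 6.1. Since $H$ is transitive on $M\setminus\{1\}$, the kernel is trivial. Thus $L\le G$.

Let $\pi\in\mathbb R\Lambda$ be the averaging projection of $\Lambda_0$, and put $\kappa=\pi\lambda_*$. Then $\kappa^*\kappa=\kappa\kappa^*=\pi$. Subscripts denote the copies of these elements in $\mathbb R\Lambda_e$ or $\mathbb R\Lambda_s$.

**Corollary 6.2.** For every vertex $x$ of $X$, we have $\|\sum_{e\ni x}\pi_e\|\le4D$ in $C_r^*N$.

*Proof.* By Lemma 4.2(a), distinct edges $e,e'$ of the same colour at $x$ lie in no common sheet. So their lamps are free. Then $p^r\|\pi_e\pi_{e'}\|$ is the norm of the adjacency operator of the Bass–Serre tree of $\Lambda_0*\Lambda_0$. This tree is $p^r$-regular, so $\|\pi_e\pi_{e'}\|\le2p^{-r/2}$.

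The sum over one colour has the same norm as the matrix $(\pi_e\pi_{e'})_{e,e'}$. That norm is at most $1+4|S|p^{-r/2}\le2$. There are at most $2D$ colours. ∎

### The central extension

We first show that
$$H_1(X;\mathbb Z)=\bigoplus_RH_1(R;\mathbb Z).\tag{6}$$
The summands generate, by the definition of $\Gamma$. Suppose that a finite nonempty family of nonzero cycles $z_R$, in distinct sheets, has sum zero. Choose a vertex $v$ in the union of their supports with $|v|$ maximal.

The low vertices of $R$ lie in the tree $\operatorname{Ball}(o_R)$, so each $z_R$ passes through a high vertex of $R$. Hence $v$ is high in every sheet $R$ whose cycle passes through it. By Lemma 5.1, there is exactly one such $R$. The edges of $z_R$ at $v$ then cannot cancel. This proves (6).

Consider the integer Heisenberg group, a central extension of $\mathbb Z^2$ by $\langle z\rangle$. Computably lift the $\mathbb Z^2$-component of each $h_f$ to this group. Along a closed path of $\widetilde\Theta$, the product of these lifts is a power of $z$. Its exponent defines an $H$-invariant homomorphism $H_1(\widetilde\Theta)\to\mathbb Z$.

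By (6), this extends to a $\Gamma$-invariant homomorphism on $H_1(X)$. Equivalently, we obtain a homomorphism $\vartheta:\mathcal N\to\mathbb Z$ on $\mathcal N=\ker(F(S)\to\Gamma)$ that is invariant under conjugation by the free group $F(S)$. Put
$$\widetilde\Gamma=(F(S)\times\langle z\rangle)/\{wz^{-\vartheta(w)}:w\in\mathcal N\},\qquad\widetilde G=N\rtimes\widetilde\Gamma.$$
Then $z$ is central of infinite order, and $\widetilde G/\langle z\rangle=G$. Represent the generators of $\mathbb Z^2$ by loops at $v_*$ in $\Theta$. The commutator of these loops has $\vartheta=1$, so lifts of the generators have commutator $z$.

The finitely generated group $\widetilde G$ is defined by the following relations:

- $w=z^{\vartheta(w)}$, for labels $w$ of closed paths in $\widetilde\Theta$;
- the centrality of $z$;
- the relations of $M$ and the $\Lambda_s$, and the action of $H$ on $M$;
- the relations (5).

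All our choices were computable, so these relations are recursively enumerable. This proves the group-theoretic assertions of Theorem 2.1.

## 7. The norm estimate

Write $W=(W_{ij})_{i,j\in\{0,1\}}$ with respect to $\mathcal H\oplus\bigoplus_{n>n_0}\mathcal H$. Define
$$T_{11}=\frac1d\sum_{s\in S}A_s\otimes\kappa_ss\in\mathrm{Mat}_m(\mathbb CG).$$
On $\ell^2(\Theta)\otimes\mathcal H$ define
$$\widehat T=\frac1d\sum_{f}\mathsf e_{f^-,f^+}\otimes A_{s(f)}\otimes\rho(\iota_f(\kappa)h_f),$$
where $f$ runs over the edges of $\Theta$. Let $J_0:\bigoplus_{n>n_0}\mathcal H\to\ell^2(\Theta)\otimes\mathcal H$ be the isometry $(\zeta_n)\mapsto\sum_n\xi_n\otimes\zeta_n$.

**Step 1: $\|\widehat T-J_0W_{11}J_0^*\|=O(d^{-1/2})$.**

For $f\in\mathcal E_{\tau,n}$ we have $\iota_f(\kappa)h_f=k_f\,l_{\tau,n}$, where
$$k_f=\iota_f(\pi)\,\iota_f(\lambda_*)\,\mu_f^{-1}\in\mathbb CM_n.$$
The trivial character of $M_n$ sends every $k_f$ to $1$. By Lemma 4.3(a), a nontrivial character sends all but at most $b_n/d$ of them to zero, and the rest to numbers of modulus one. Applying Lemma 4.1(a) and (b) one character at a time gives
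$$\Bigl\|\frac1d\sum_{f\in\mathcal E_{\tau,n}}\mathsf e_{f^-,f^+}\otimes k_f-\xi_{n+\alpha_\tau}\xi_{n+\beta_\tau}^*\otimes a_n\Bigr\|\le\frac3{\sqrt d}.$$
For fixed $\tau$, different values of $n$ occupy disjoint rows and disjoint columns. Summing over $\tau$ proves the estimate.

**Step 2: transfer to the group.**

Fix a base vertex and a spanning tree as in Section 5. Call a pair $(v,g)\in\Theta\times G$ *owned* if the sheet $\bar gH$ owns the vertex $\bar gg_v$. Suppressing the factor $\mathbb C^m$, define
$$\Sigma(\delta_v\otimes\delta_g)=\begin{cases}\delta_{gg_v}&\text{if }(v,g)\text{ is owned},\\0&\text{otherwise.}\end{cases}$$
Distinct owned pairs have distinct images, by Lemma 5.1(a) and because sheets are embedded. So $\Sigma:\ell^2(\Theta)\otimes\mathcal H\to\mathcal H$ is a partial isometry, and $\Pi=\Sigma^*\Sigma$ is the projection onto the owned pairs. We claim that
$$\|\rho(T_{11})-\Sigma\widehat T\Sigma^*\|=O(d^{-1/2}).\tag{7}$$

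Decompose $\ell^2G=\bigoplus_{x\in\Gamma}\ell^2(Nx)$, and identify each summand with $\ell^2N$. Then $\rho(T_{11})=\sum_eT_e$, where $e$ runs over the edges of $X$ and
$$T_e=d^{-1}\,\mathsf e_{e^-,e^+}\otimes A_{s(e)}\otimes\rho_N(\kappa_e).$$
By (4) and (5),
$$g\,g_{f^-}\,\lambda_{s(f)}\,s(f)=g\,\iota_f(\lambda)\,h_f\,g_{f^+}.$$
Comparing matrix entries, we see that $\Sigma\widehat T\Sigma^*$ is the sum of the $T_e$ over those edges that lie in a sheet owning both their endpoints. By Lemma 5.1(b), all the remaining edges belong to the spanning tree.

Consider the remaining edges that point away from $o$. They have distinct terminal vertices, so $T_eT_{e'}^*=0$ for $e\ne e'$. Summing over these edges and using Corollary 6.2, we obtain
$$\Bigl\|\sum T_e\Bigr\|^2=\Bigl\|\sum T_eT_e^*\Bigr\|\le\frac{4D}{d^2}\max_\tau\|A_\tau\|^2=O(1/d).$$
For the edges that point towards $o$, use $T_e^*T_{e'}$ instead. This proves (7).

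**Step 3: the isometry.**

Fix $g\in G$ and $n>n_0$, and let $R=\bar gH$. The unowned pairs $(v,g)$ with $v\in V_n$ correspond to distinct vertices of $\operatorname{Ball}(o_R)$. If this ball meets layer $n$, its centre lies in a layer $n'\le2n$. So there are at most $\sqrt{2n}$ such pairs.

The operator $(1-\Pi)J_0$ sends distinct basis vectors to orthogonal vectors. Therefore
$$\|(1-\Pi)J_0\|^2\le\sup_{n>n_0}\frac{\sqrt{2n}}{b_n}=o(1).\tag{8}$$
It follows that the polar part $J$ of $\Sigma J_0$ is an isometry with $\|J-\Sigma J_0\|=o(1)$. Steps 1 and 2 now give
$$\|\rho(T_{11})-JW_{11}J^*\|=O(d^{-1/2})+o(1).\tag{9}$$

**Step 4: the first coordinate.**

Put $a=a_{n_0}$ and $V=V_{n_0+1}$. Let $\iota:\mathcal H\to\bigoplus_{n>n_0}\mathcal H$ be the inclusion of coordinate $n_0+1$. There are matrices $w_{00},w_{10},w_{01}$ over $\mathbb CL$, of norm $O(1)$, such that
$$W_{00}=\rho(w_{00}),\qquad W_{10}=\iota\rho(w_{10}),\qquad W_{01}=\rho(w_{01})\iota^*.$$
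By the definition of a band pattern, $aw_{10}=w_{10}$ and $w_{01}a=w_{01}$. Define
$$I=|V|^{-1/2}\sum_{v\in V}g_v^{-1}a\in\mathbb RG.$$

Let $\Sigma':\ell^2(V)\otimes\mathcal H\to\mathcal H$ be the row operator with entries $\rho(g_v^{-1}a)$. If $f$ is the ray edge leaving $v\in V$, then $\iota_f(\Lambda_0)\subset M_{n_0}$. So (5) gives $g_v^{-1}ag_v\le\pi_{s(f)}$. These labels $s(f)$ are distinct by Lemma 4.2(b). By Corollary 6.2,
$$\|\Sigma'\|^2=\Bigl\|\sum_{v\in V}g_v^{-1}ag_v\Bigr\|\le\Bigl\|\sum_{s\in S}\pi_s\Bigr\|\le4D.$$

Whether $(v,g)$ is owned depends only on $v$ and $\bar g$. So $\Pi$ commutes with $1\otimes\rho(a)$, and
$$\rho(I)-\Sigma J_0\iota\rho(a)=\Sigma'(1-\Pi)J_0\iota.$$
By (8), it follows that $\|\rho(I)-J\iota\rho(a)\|=o(1)$. Finally, put
$$T=\begin{pmatrix}w_{00}&w_{01}I^*\\ Iw_{10}&T_{11}\end{pmatrix}.$$
This matrix is real if the $A_\tau$ are real. Together with (9), the last estimate gives
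$$\|\rho(T)-(1\oplus J)W(1\oplus J)^*\|=O(d^{-1/2})+o(1).$$
Choosing first $d$ and then $n_0$ large completes the proof of Theorem 2.1, and hence of Theorems A, B and C. ∎
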